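\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\rsp}{\raisebox{0em}[2.7ex][1.3ex]{\rule{0em}{2ex} }}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tz}{\tilde z}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[$2$-class field towers of length $4$]
{Imaginary quadratic number fields with $2$-class field towers of length $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

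\begin{abstract}
We show that infinitely many imaginary quadratic number fields with
$2$-class group of type $(2,2,2)$ have a finite $2$-class field tower of
length exactly $4$. One of them is $\Q(\sqrt{-9230}\,)$.
\end{abstract}

\maketitle

\section{Introduction}

Consider the $2$-class field tower $k = k^0 \subseteq k^1 \subseteq \cdots$
of an imaginary quadratic number field $k$. Its length is the least $\ell$
with $k^\ell = k^{\ell+1}$, and little is known about the finite values that
$\ell$ can take. F.~Lemmermeyer \cite{L1} found an infinite family with
$\Cl_2(k) \simeq (2,2,2)$ and $\ell = 2$. Benjamin, Lemmermeyer and Snyder
\cite{BLS} then determined all fields with $\Cl_2(k) \simeq (2,2,2)$ and
$\ell = 2$ whose discriminant contains three negative prime discriminants.
Individual fields with $\ell = 3$ were found with the help of computers by
Bush \cite{Bu} and, for the type $(2,2,2)$, by Nover \cite{No}; see \cite{BM}
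for $3$-class field towers of length $3$. Every finite length occurs for
number fields of unrestricted degree (Ozaki \cite{Oz}). We know of no
imaginary quadratic field, however, that has been shown to have a finite
$p$-class field tower of length $>3$ for any prime $p$. Here we construct
infinitely many such fields. The proof needs no machine computation.

We put $k^\infty = \bigcup k^n$. If $p \not\equiv 3 \bmod 4$ is prime and
$a$ is a square in $\Z_p^\times$, then $(a/p)_4$ is $+1$ or $-1$ according
as $a$ is a fourth power in $\Z_p$ or not. A number field $M$ will be called
\emph{odd} if it is totally real and its class number in the strict sense is
odd. For each prime ideal $\fq \nmid 2$ of an odd field $M$ there is a
$\pi \in M^\times$, unique up to squares, such that $\fq$ is the only finite
prime ramified in $M(\sqrt{\pi}\,)/M$ (Lemma \ref{Lodd}). We call $\pi$ a
\emph{primary element} for $\fq$, and we always choose it so that it
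generates an odd power of $\fq$.

Let $d_1, d_2, d_3$ be distinct positive prime discriminants, let $p_i$ be
the prime dividing $d_i$, and assume that
\begin{equation}\label{E1}
 \Big(\frac{d_i}{p_j}\Big) = -1 \quad (i \ne j), \qquad
 \Big(\frac{d_1d_2}{p_3}\Big)_4 \Big(\frac{d_2d_3}{p_1}\Big)_4
 \Big(\frac{d_3d_1}{p_2}\Big)_4 = -1 .
\end{equation}
By \cite[Sect.~2]{L2}, the first condition implies that
$\Q(\sqrt{p_1p_2p_3}\,)$ has a unique quaternion extension $L$ of degree $8$
which is normal over $\Q$ and unramified at the finite primes, and that
$\Gal(L/\Q)$ is the central product $D_4 \curlyvee C_4$ of order $16$. The
second condition says that $L$ is totally real (Hettkamp; see
\cite[Sect.~3]{L2}). Put $E = \Q(\sqrt{p_1}, \sqrt{p_2}\,)$, and let $F$ be
the inertia field of a prime of $L$ above $p_3$; it has degree $8$. We shall
see that $E$, $F$ and $L$ are odd. Now let $q$ be a prime with
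\begin{equation}\label{E2}
 q \equiv 3 \bmod 4, \qquad (d_1/q) = (d_2/q) = +1, \qquad (d_3/q) = -1 .
\end{equation}
Each of the fields $M = E, F$ has four conjugate prime ideals of degree $1$
above $q$. We let $\nu_M$ denote the number of real places of $M$ at which a
primary element for one of them is negative.

\begin{thm}\label{main}
Assume \eqref{E1} and \eqref{E2}, and put $k = \Q(\sqrt{-p_1p_2p_3q}\,)$ and
$K = L(\sqrt{-q}\,)$. Then $\Cl_2(k) \simeq (2,2,2)$, and $K$ is an
unramified quadratic extension of $k^1$.
\begin{enumerate}
\item[i)] If $\nu_E = 3$ and $\nu_F = 5$, then the $2$-class field tower of
 $k$ is finite, and $\Gal(k^\infty/K)$ has nilpotency class at most $4$.
\item[ii)] If in addition $(-q/p_1)_4 = (-q/p_2)_4 = -1$, then
 $$ k^3 \ne k^4 = k^5, $$
 and $\Cl_2(K) \simeq (4,4,4,4,4,4,2^n)$ for some $n \ge 2$.
\item[iii)] If $\nu_F = 1$, then the $2$-class field tower of $k$ is infinite.
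\end{enumerate}
For every triple satisfying \eqref{E1}, the primes $q$ to which ii) applies
have density $1/256$. For $(d_1,d_2,d_3) = (8,5,13)$ they include $q = 71$.
\end{thm}

Case iii) also occurs for a set of primes of positive density with
$(-q/p_1)_4 = (-q/p_2)_4 = -1$. Thus the rational residue symbols in ii) do
not suffice for finiteness, and a further condition such as the one on
$\nu_F$ is needed. The same method works for class groups of rank $2$, the
least rank for which $\ell > 1$ is possible:

\begin{thm}\label{rank2}
Let $p_1, p_2$ be primes such that $\Q(\sqrt{p_1p_2}\,)$ has $2$-class number
$8$ and a unit of norm $-1$; an example is $p_1p_2 = 226$. Then for a set of
primes $q \equiv 3 \bmod 4$ of positive density, the $2$-class field tower of
$\Q(\sqrt{-p_1p_2q}\,)$ is finite of length $4$ or $5$.
\end{thm}

One would like to know whether the finite towers of imaginary quadratic
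fields have unbounded length; see \cite{BB} for group theoretical evidence
when $p = 3$. We have not been able to decide this.

Martinet \cite{Mar} and Schoof \cite{Sch} constructed infinite towers by
passing to quadratic extensions of class fields, as we pass to $K/L$. We use
this step to prove finiteness. The group $\Gal(k^\infty/K)$ has seven
generators, and the sixteen real places of $L$ impose commutator relations on
them, in the manner of Koch's presentations \cite{Ko}. The leading terms of
these relations depend only on the signs of a primary element. For the signs
in i) they define a nilpotent Lie algebra.

\section{Preliminary Results on Totally Real Fields}

If $M(\sqrt{\beta}\,)/M$ is unramified at a finite prime $\fp$, we put
$(\beta/\fp) = +1$ or $-1$ according as $\beta$ is a square in $M_\fp$ or
not. Quadratic characters are allowed to be trivial. Our first lemma is
classical.

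\begin{lem}\label{Lodd}
Let $M$ be an odd field.
\begin{enumerate}
\item[i)] Let quadratic characters of the local Galois groups at all finite
 primes be given, almost all of them unramified. Then exactly one global
 quadratic character agrees with them on all inertia groups. In particular,
 primary elements exist and are unique up to squares.
\item[ii)] For each real place $v$ there is a unit $\eps_v$ which is negative
 at $v$ only. A primary element for $\fq$ has sign $(\eps_v/\fq)$ at $v$.
\item[iii)] If $\pi$ is primary for a prime $\fq \mid q$ of degree $1$, then
 its norm to an odd subfield is primary for the prime below $\fq$. Its
 absolute norm is an odd power of $q^* = \pm q \equiv 1 \bmod 4$.
\item[iv)] A totally real quadratic extension $M'/M$ in which exactly one
 finite prime ramifies is odd.
\end{enumerate}
\end{lem}

\begin{proof}
Since the strict class number is odd, there are units of all signatures, and
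totally positive units are squares. Hence the product of the local unit
groups modulo squares maps isomorphically onto the id\`ele class group modulo
squares. This gives i). For ii), apply the product formula to the Hilbert
symbols $(\eps_v,\pi)$. Part iii) follows from the formula
$(N\pi,u)_\fp = \prod_{\fP \mid \fp} (\pi,u)_\fP$ for local units $u$.
If iv) were false, the strict $2$-class field of $M'$ would have degree $>2$
over $M$. An inertia group, which has order $2$, would then lie in a subgroup
of index $2$, and the fixed field of this subgroup would be unramified over
$M$ at all finite primes.
\end{proof}

The next formula is of the same kind as the evaluation of spins with respect
to an involution in \cite{FIMR}.

\begin{lem}\label{Lspin}
Let $M = M_0(\sqrt{m}\,)$ be an odd field with $\Gal(M/M_0) = \{1,\sigma\}$,
and assume that $m$ has odd valuation at every prime of $M_0$ which ramifies
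in $M$. Let $\pi$ be primary for $\fq \ne \sigma\fq$, and let $r$ be the
number of real places of $M_0$ above which both $\pi$ and $\sigma\pi$ are
negative. Then
$$ (\pi/\sigma\fq) = (-1)^r \prod\nolimits_\fP (\pi/\fP), $$
where $\fP$ runs through the primes of $M$ ramified over $M_0$.
\end{lem}

\begin{proof}
The extension $M(\sqrt{\pi},\sqrt{\sigma\pi}\,)/M_0$ is dihedral of degree
$8$, and its central involution $\epsilon$ changes the signs of both square
roots. The obstruction to embedding it into a dihedral extension of degree
$16$ is an element of order $\le 2$ in the Brauer group of $M_0$. It is
therefore nontrivial at an even number of places. Unramified places do not
contribute. Noncentral involutions lift to involutions, while $\epsilon$
lifts to elements of order $4$, so exactly $r$ real places contribute.

The ramified finite primes $\fp$ lie below $\sigma\fq$ or below some $\fP$.
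In both cases the inertia group is generated by a noncentral involution $s$.
The decomposition group is $\la s \ra$ if the corresponding symbol
$(\pi/\sigma\fq)$ or $(\pi/\fP)$ is $+1$, and then there is no obstruction.
Otherwise it is $\la s,\epsilon \ra$, and the local extension is generated by
$\sqrt{u}$ and $\sqrt{\beta}$. Here $\sqrt u$ generates the unramified
quadratic extension, and $\epsilon$ fixes $\sqrt\beta$, where
$\beta = \pi \cdot \sigma\pi$ or $\beta = m$, respectively. The local problem
asks for a dihedral extension of degree $8$ which is cyclic over
$M_{0,\fp}(\sqrt\beta\,)$. Its obstruction is $(u,u\beta)_\fp$, and this is
$-1$ because $\beta$ has odd valuation.
\end{proof}

For the rest of this section we assume \eqref{E1} and \eqref{E2}. The group
$B = \Gal(L/\Q)$ is generated by involutions $x_i$ which generate inertia
groups at the $p_i$, and we choose $x_3$ with fixed field $F$. The $x_i$
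represent the three classes of noncentral involutions of
$D_4 \curlyvee C_4$. Hence $[x_i,x_j] = \zeta$ for $i \ne j$, where $\zeta$
is the central involution.

\begin{lem}\label{LEFL}
We have $\Cl_2(k) \simeq (2,2,2)$, and the fields $E$, $F$, $L$ are odd.
\end{lem}

\begin{proof}
By R\'edei and Reichardt, $\Cl_2(k)$ is elementary unless the discriminant
splits into two nontrivial coprime discriminants, each of which has Kronecker
symbol $+1$ at all primes dividing the other. By \eqref{E2}, $-q$ and $d_3$
would lie in the same factor. Then two of the $d_i$ would lie in one factor
and the third in the other, and the symbol at either of those two would be
$-1$. So there is no such factorization.

A decomposition group at $p_3$ in $B$ contains $x_1x_2$ or $\zeta x_1x_2$,
hence also its square $\zeta$, and so has order $8$. Thus $L$ has just two
primes above $p_3$, with inertia groups $\la x_3 \ra$ and
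$\la \zeta x_3 \ra$. It follows that exactly one finite prime ramifies in
each step of $\Q \subset \Q(\sqrt{p_1}\,) \subset E \subset F \subset L$, and
Lemma \ref{Lodd}.iv) applies.
\end{proof}

\begin{lem}\label{Lsym}
Let $\varpi$ be primary for a prime $\fq \mid q$ of $E$, and assume that
$\nu_E = 3$. Then $(\varpi/x_1x_2\fq) = -1$, and
$(\varpi/x_i\fq) = -(-q/p_i)_4$ for $i = 1,2$.
\end{lem}

\begin{proof}
Lemma \ref{Lspin} applies with $r = 1$ to each of the three quadratic
subfields of $E$. Since $E/\Q(\sqrt{p_1p_2}\,)$ is unramified, the first
claim follows. It remains to show $(\varpi/\fP) = (-q/p)_4$, where $\fP$ is
the unique prime of $E$ above $p = p_i$.

Let $\lambda$ be the norm of $\varpi$ to $\Q(\sqrt p\,)$, and put
$R = \Q_p(\sqrt p\,)$. Then
$(\varpi/\fP) = (\varpi,\sqrt p\,)_{E_\fP} = (\lambda,\sqrt p\,)_R$. As
$\lambda$ is primary, we have $\lambda = \delta\eta^2$ with $\eta \in R$ and
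$\delta \in \Z_p^\times$, where $\Q_p(\sqrt\delta\,)/\Q_p$ is unramified.
The symbol is $+1$ exactly when $\delta$ is a square. Taking norms gives
$(-q)^h = \delta^2 (N\eta)^2$ with $h$ odd, and one of $\pm N\eta$ is a
square in $\Z_p$. Hence $-q$ is a fourth power exactly when $\delta$ is a
square.
\end{proof}

Put $\Omega = \Z/8\Z$. The group $B$ acts on $\Omega$ by
\begin{equation}\label{Eact}
 x_1(j) = 1-j, \qquad x_2(j) = 3-j, \qquad x_3(j) = 5j, \qquad \zeta(j) = j+4 .
\end{equation}
This action is transitive, and the stabilizer of $0$ is $\la x_3 \ra$. By
\eqref{E2} there is a prime $\fq_0 \mid q$ of $L$ with decomposition group
$\la x_3 \ra$. Let $\pi_0 \in F$ be primary for $\fq_0 \cap F$; it is also
primary for $\fq_0$ in $L$. For $\sigma \in B$ with $\sigma(0) = j$ we put
$\fq_j = \sigma\fq_0$ and $\pi_j = \sigma\pi_0$. Then
$\varpi_j = \pi_j\pi_{j+4}$ is primary for $\fq_j \cap E$. To each real place
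$v$ of $L$ we attach the \emph{sign set}
$$ C_v = \{ j \in \Omega : \pi_j \text{ is negative at } v \} . $$
These sets have $\nu_F$ elements and form one orbit under $B$.

Let $\cC$ be the family of the sixteen translates of $\{0,1,2,3,5\}$ and
$\{0,1,2,3,6\}$. The maps $j \mapsto -j$ and $j \mapsto 5j$ interchange the
two classes of translates. Hence $\cC$ is stable under all maps
$j \mapsto uj+c$ with $u$ odd.

\begin{lem}\label{Lsign}
If $\nu_E = 3$ and $\nu_F = 5$, then, after interchanging $p_1$ and $p_2$ and
choosing $x_1$, $x_2$ anew if necessary, the sign sets are the members of
$\cC$.
\end{lem}

\begin{proof}
The assumption says that $C_v$ is one of the $32$ sets of five elements which
meet every residue class modulo $4$. An element of $B$ fixing such a set $C$
fixes a class modulo $4$, and so lies in $\la x_3,\zeta \ra$. Each nontrivial
element of this group adds $4$ to all even or to all odd residues. But $C$
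contains both an even and an odd $j$ with $j+4 \notin C$. Thus $B$ acts
freely, and there are two orbits, one of which is $\cC$.

Now relabel $\Omega$ by adding $2$ to the odd residues. Then \eqref{Eact}
remains true if $x_1$, $x_2$ are replaced by $\zeta x_2$, $x_1$, which
generate inertia groups at $p_2$, $p_1$. The relabelling interchanges the two
orbits, as it sends $\{0,1,2,3,5\}$ to $\{0,2,3,5,7\} \notin \cC$.
\end{proof}

\section{A Nilpotent Lie Algebra}\label{SLie}

Let $V$ be the $\F_2$-vector space with basis $z_j$ ($j \in \Omega$). We
identify subsets of $\Omega$ with vectors in $V$. The subsets of even order
form a subspace $V^+$ with basis $v_j = z_0+z_j$ ($j \ne 0$), and we put
$v_0 = 0$. For a subset $C$ of odd order define
$$ \psi(C) = \sum_{\{i,j\} \subseteq C} z_i \wedge z_j
           = \sum_{\{i,j\} \subseteq C} v_i \wedge v_j \ \in \Lambda^2 V^+ .$$
Let $\fg = \fg_1 \oplus \fg_2 \oplus \cdots$ be the free Lie algebra over
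$\F_2$ on $\fg_1 = V^+$ modulo the quadratic relations $\psi(C) = 0$ for
$C \in \cC$. We shall work with the following basis of $V^+$:
$$ e = z_0+z_1, \quad a = z_0+z_2, \quad b = z_1+z_3, \quad
   P_j = z_j+z_{j+4} \quad (j \bmod 4). $$
Put $W = \la P_0,P_1,P_2,P_3 \ra$ and $V_0 = W + \la a,b \ra$.

\begin{prop}\label{PLie}
The Lie algebra $\fg$ has the following properties.
\begin{enumerate}
\item[i)] The brackets $[P_i,P_j]$ with $i \ne j$ are all equal to one
 element $\alpha \ne 0$.
\item[ii)] $\fg_4 = [V_0,\fg_3]$ and $[\fg_2,\fg_2] = 0$.
\item[iii)] $\fg_5 = 0$.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. We write $xy$ for $[x,y]$ and
$xyw$ for $[x,[y,w]]$, and we let $J(x,y,w)$ denote the Jacobi identity
$xyw + yxw = [xy,w]$.

\subsection{Degree $2$}

Table \ref{T1} defines a linear map from $\Lambda^2V^+$ onto a space with
basis $\xi, h_0, h_1, h_2, h_3, \alpha$. Substitution shows that it kills
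the sixteen elements $\psi(C)$. For $C = \{0,1,2,3,5\}$, for instance, the
entries $12$, $13$, $15$, $23$, $25$, $35$ add up to $0$.

\begin{table}[h]
\caption{}\label{T1}
\begin{center}
\begin{tabular}{|c|l||c|l||c|l|} \hline
\rsp $ij$ & $v_iv_j$ & $ij$ & $v_iv_j$ & $ij$ & $v_iv_j$ \\ \hline\hline
\rsp $12$ & $\xi+h_0+h_3+\alpha$ & $24$ & $h_0$ & $37$ & $\xi+h_1+h_2$ \\
\rsp $13$ & $h_2+\alpha$ & $25$ & $\xi+h_0+h_3+\alpha$ & $45$ & $\xi+\alpha$ \\
\rsp $14$ & $\xi$ & $26$ & $h_2+\alpha$ & $46$ & $h_0+\alpha$ \\
\rsp $15$ & $\xi+h_2+h_3$ & $27$ & $h_1+\alpha$ & $47$ & $\xi$ \\
\rsp $16$ & $h_3+\alpha$ & $34$ & $\xi+\alpha$ & $56$ & $h_3$ \\
\rsp $17$ & $\xi+h_1+h_3$ & $35$ & $\xi+h_1+h_3+\alpha$ & $57$ & $h_2+\alpha$ \\
\rsp $23$ & $h_1$ & $36$ & $\xi+h_0+h_1$ & $67$ & $\xi+h_0+h_1$ \\ \hline
\end{tabular}
\end{center}
\end{table}

The $\psi(C)$ span a space of dimension at least $15$. To see this, put
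$\Lambda = \F_2[T]/(T^8-1)$, and map $\Lambda^2V$ to
$\Lambda \oplus \Lambda$ by sending $z_j \wedge z_{j+1}$ to $(T^j,0)$,
$z_j \wedge z_{j+2}$ to $(0,T^j)$, and the other basis vectors to $0$. The
images of the $\psi(C)$ span the $\Lambda$-module generated by
$(1+T+T^2,\,1+T+T^3)$ and $(1+T+T^2,\,1+T+T^6)$. Here $1+T+T^2$ is a unit and
$T^3+T^6$ is a unit times $1+T$, so this module has dimension $8+7$. Since
$\dim \Lambda^2V^+ = 21$, Table \ref{T1} describes $\fg_2$.

In the new basis it reads $P_iP_j = \alpha$ for $i \ne j$, which proves i),
and
$$ \begin{array}{lll}
 aP_0 = h_0, & bP_0 = \alpha, & eP_0 = \xi, \\
 aP_1 = 0, & bP_1 = h_1, & eP_1 = \xi+h_2+h_3, \\
 aP_2 = h_2+\alpha, & bP_2 = 0, & eP_2 = \xi+h_0, \\
 aP_3 = \alpha, & bP_3 = h_3+\alpha, & eP_3 = \xi+h_1+h_2+h_3+\alpha, \\
 ea = \xi+h_0+h_3+\alpha, \quad & eb = h_2+\alpha, \quad &
 ab = \xi+h_0+h_1+h_3+\alpha .
\end{array} $$
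The translation $\tau: j \mapsto j+1$ is an automorphism of $\fg$. It fixes
$\alpha$ and acts by
\begin{gather*}
 P_j \mapsto P_{j+1}, \qquad a \mapsto b \mapsto a+P_0, \qquad e \mapsto e+a, \\
 h_0 \mapsto h_1 \mapsto h_2 \mapsto h_3 \mapsto h_0+\alpha, \qquad
 \xi \mapsto \xi+h_2+h_3 .
\end{gather*}

Let $\fm$ be the subalgebra generated by $V_0$. Since $\fg_2 = [V_0,V_0]$,
it is normalized by $e$. Hence
$\fm = V_0 \oplus \fg_2 \oplus \fg_3 \oplus \cdots$, and in particular
$\fg_4 = [V_0,\fg_3]$.

\subsection{Degree $3$}

The identities $J(P_i,P_j,P_l)$ give $(P_i+P_j+P_l)\alpha = 0$ for distinct
$i,j,l$, so $W\alpha = 0$. Then $J(a,P_1,P_3)$ and $J(b,P_0,P_2)$ give
$a\alpha = b\alpha = 0$. Thus $\alpha$ is central in $\fm$. As operators on
$\fm$, therefore, the $P_j$ commute with each other, $a$ commutes with $P_1$
and $P_3$, and $b$ commutes with $P_0$ and $P_2$.

Put $s_j = P_jh_j$ and $\fs = \la s_0,s_1,s_2,s_3 \ra$. Put $t_j = ah_j$ for
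even $j$ and $t_j = bh_j$ for odd $j$. We claim that $\fg_1$ acts on $\fg_2$
as in Table \ref{T2}, whose last row is to be read modulo $\fs$.

\begin{table}[h]
\caption{}\label{T2}
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|} \hline
\rsp & $h_0$ & $h_1$ & $h_2$ & $h_3$ & $\xi$ & $\alpha$ \\ \hline\hline
\rsp $P_0$ & $s_0$ & $0$ & $s_1+s_3$ & $0$ & $0$ & $0$ \\
\rsp $P_1$ & $0$ & $s_1$ & $0$ & $s_0+s_2$ & $s_0+s_2$ & $0$ \\
\rsp $P_2$ & $s_1+s_3$ & $0$ & $s_2$ & $0$ & $s_1+s_2+s_3$ & $0$ \\
\rsp $P_3$ & $0$ & $s_0+s_2$ & $0$ & $s_3$ & $s_0+s_2$ & $0$ \\
\rsp $a$ & $t_0$ & $s_1$ & $t_2$ & $s_3$ & $t_2+s_3$ & $0$ \\
\rsp $b$ & $s_0$ & $t_1$ & $s_2$ & $t_3$ & $s_0+s_2$ & $0$ \\ \hline
\rsp $e$ & $t_2$ & $t_3$ & $t_0+t_2$ & $t_1+t_3$ & $t_1+t_3$ & $0$ \\ \hline
\end{tabular}
\end{center}
\end{table}

Indeed, $J(a,P_i,P_j)$ and $J(b,P_i,P_j)$ show that $P_ih_j = 0$ for odd
$i+j$, and that we may put $m = P_0h_2 = P_2h_0$ and $m' = P_1h_3 = P_3h_1$.
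With $w_j = P_j\xi$, the identities $J(e,P_i,P_j)$ for
$ij = 01, 02, 03, 12, 13$ read
\begin{align*}
 e\alpha & = w_0+w_1+m = w_0+w_2+s_0 = w_0+w_3+m \\
         & = w_1+w_2+s_2 = w_1+w_3+s_1+s_3+m' .
\end{align*}
Hence $w_3 = w_1$ and $e\alpha = m+s_0+s_2 = m'+s_1+s_3$. From $J(a,b,P_j)$
we get
$$ bh_0 = w_0+s_0, \quad ah_1 = w_1+m'+s_1, \quad bh_2 = w_2+m, \quad
   ah_3 = w_1+m'+s_3 . $$
Next, $J(e,a,P_1+P_3)$ says $e\alpha + ah_1 = m'+s_3$, so $w_1 = m'$. Likewise
$J(e,b,P_0+P_2)$ says $e\alpha + bh_0 = m+s_2$, so $w_0 = 0$. It follows that
$m' = s_0+s_2$, $m = s_1+s_3$ and $w_2 = s_1+s_2+s_3$. The entries $a\xi$ and
$b\xi$ now come from $J(e,a,P_1)$ and $J(e,b,P_2)$. The first five entries of
the last row come, in this order, from $J(e,a,P_0)$, $J(e,b,P_1)$,
$J(e,a,P_2)$, $J(e,b,P_3)$ and $J(e,a,b)$.

Thus $\fg_3$ is spanned by the $s_j$ and $t_j$. Note that
$\tau s_j = s_{j+1}$, $\tau t_0 = t_1$ and $\tau t_2 = t_3$.

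\subsection{Degree $4$}

For odd $i+j$ we have $P_is_j = P_jP_ih_j = 0$. Moreover
$P_2s_0 = P_0P_2h_0 = P_0(s_1+s_3) = 0$ and $P_0(s_0+s_2) = P_1P_0h_3 = 0$.
Applying $\tau$ we conclude that $W\fs = 0$. This gives
$as_1 = P_1ah_1 = 0$, $as_3 = P_3ah_3 = 0$ and $a(s_0+s_2) = P_1ah_3 = 0$.
Hence $bs_0 = bs_2 = 0$, and we may put
$$ X = as_0 = as_2, \qquad X' = \tau X = bs_1 = bs_3 . $$

On $\fm$, the element $h_j$ acts as $w \mapsto aP_jw + P_jaw$ for even $j$,
and as $w \mapsto bP_jw + P_jbw$ for odd $j$. From $[h_j,h_j] = 0$ we get
$P_0t_0 = P_2t_2 = X$. With $Y = P_0t_2$, Table \ref{T2} now gives
$$ [h_0,h_2] = [h_0,\xi] = Y, \qquad [h_1,h_3] = \tau Y, $$
and shows that all other brackets of basis elements of $\fg_2$ vanish.

The identity $J(a,b,\xi+h_2)$ therefore reads $as_0+bs_3 = 0$, so $X = X'$.
The identity $J(e,P_0,h_0)$ reads $es_0+Y = Y$, so $es_0 = 0$. Applying the
powers of $\tau$ we find $es_1 = 0$ and $es_2 = es_3 = X$. Finally
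$J(e,P_0,h_2)$ reads $e(s_1+s_3) + P_0(t_0+t_2) = 0$, that is, $Y = 0$. This
proves ii). It also shows that $\fg_1\fs = \la X \ra$, and that $xyw = yxw$
for $x,y \in \fg_1$ and $w \in \fg_2$.

\subsection{Degree $5$}

From $X = as_0 = bs_1$ and $W\fs = 0$ we get $WX = 0$. Since $X = P_1t_1$ and
$at_1 = bah_1 = X$, we have $aX = P_1at_1 = 0$, and then $bX = 0$ by applying
$\tau$. Thus $V_0V_0\fs = 0$, and so $[\fg_2,\fs] = 0$.

For $x \in \fg_1$ and $w,w' \in \fg_2$, part ii) gives $[xw,w'] = [w,xw']$.
Hence $w'$ commutes with $x\fg_2$ whenever $xw' \in \fs$. Taking $x = e$, we
see that $\xi+h_3$ commutes with $\fg_3$. So does
$(1+\tau)(\xi+h_3) = h_0+h_2+\alpha$. Taking $x = a$, we see that $h_1$,
$h_3$, $\xi+h_2$ and $\alpha$ commute with $t_0$ and $t_2$. These six
elements span $\fg_2$. Applying $\tau$ we obtain $[\fg_2,\fg_3] = 0$, so
$xyw = yxw$ holds for $w \in \fg_3$ as well. In particular
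$eX = aes_0 = 0$, and $X$ is central in $\fg$.

Now compute modulo $X$. We have $W\fg_3 = \fg_1W\fg_2 \equiv 0$. Also
$bt_j = as_j \equiv 0$ for even $j$, and $at_j = bs_j \equiv 0$ for odd $j$.
Furthermore
$$ et_2 \equiv ae\xi \equiv a(t_1+t_3) \equiv 0, \qquad
   et_2 = aeh_2 \equiv at_0+at_2, \qquad et_0 = aeh_0 \equiv at_2 . $$
So $Z = at_2$ satisfies $Z \equiv at_0 \equiv et_0$, and $\fg_4$ is spanned
by $X$, $Z$ and $\tau Z$. For $x \in W + \la b,e \ra$ we have
$xZ = axt_2 = 0$, and finally $aZ = aet_0 = eat_0 = eZ = 0$. Hence $Z$ is
central, and $\fg_5 = 0$. This completes the proof of Proposition \ref{PLie}.

\section{The $2$-class field tower of $k$}

We begin in a setting which covers both theorems. Let $L/\Q$ be a normal
extension of degree $16$ such that $L$ is odd and unramified over a quadratic
subfield $\Q(\sqrt m\,)$. Let $q \equiv 3 \bmod 4$ be a prime which is
unramified in $L$ and splits into eight primes $\fq_j$ ($j \in \Omega$).
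Choose primary elements $\pi_j$, and define the sign sets $C_v$ as before.
Put $k = \Q(\sqrt{-mq}\,)$ and $K = L(\sqrt{-q}\,)$. Then $K/k$ is
unramified. By Abhyankar's lemma, $k^\infty$ is the maximal pro-$2$ extension
of $L$ which is unramified outside $q\infty$ and has ramification index
$\le 2$ above $q$. We put
$$ G = \Gal(k^\infty/k), \qquad \Gamma = \Gal(k^\infty/L), \qquad
   H = \Gal(k^\infty/K). $$
The length of the tower is the derived length of $G$.

Let $\tz_j \in \Gamma$ be an involution generating an inertia group at
$\fq_j$. By Lemma \ref{Lodd}.i), the Frattini subgroup of $\Gamma$ has fixed
field $L(\sqrt{\pi_0},\ldots,\sqrt{\pi_7}\,)$. We may therefore identify the
Frattini quotient of $\Gamma$ with $V$, so that $\tz_j$ maps to $z_j$. A
complex conjugation at $v$ maps to $C_v$, and $\Gal(L/\Q)$ permutes the $z_j$
as it permutes the $\fq_j$. Let $f_j \in V$ be the image of a Frobenius
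element at $\fq_j$; it is defined modulo $z_j$.

The $\tz_j$ generate $\Gamma$, and none of them lies in $H$. Hence $H$ is
generated by the seven elements $g_j = \tz_0\tz_j$, and its Frattini quotient
is $V^+$. Let $H = H_1 \supseteq H_2 \supseteq \cdots$ be the lower central
series, and write the groups $\gr_i = H_i/H_{i+1}$ additively. We put
$A = \gr_1 \simeq \Cl_2(K)$. Since $\tz_0$ inverts the $g_j$, every $\tz_j$
acts on $A$ as $-1$.

\subsection{Proof that the tower is finite}

In view of Lemmas \ref{LEFL} and \ref{Lsign}, the next result proves Theorem
\ref{main}.i).

\begin{prop}\label{Pfin}
If the sign sets are the members of $\cC$, then the Lie algebra
$\bigoplus \gr_i/2\gr_i$ is a quotient of $\fg$, and $H$ is a finite group of
class at most $4$.
\end{prop}

\begin{proof}
For $w \in H$ we have $(\tz_0w)^2 = (\tz_0w\tz_0)\,w \in H_2$. Let $\Psi(w)$
be the class of this element in $\gr_2/2\gr_2$. Then
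$$ \Psi(ww') = \Psi(w) + \Psi(w') + [w,w'], \qquad \Psi(g_j) = 0 . $$
In particular $\Psi(ww'^2) = \Psi(w)$, so $\Psi(w)$ depends only on the image
of $w$ in $V^+$. A complex conjugation at $v$ has the form $\tz_0w$, where
$w$ has image $\sum_{j \in C_v} v_j$. Since its square is $1$, we get
$0 = \Psi(w) = \sum_{\{i,j\} \subseteq C_v} [v_i,v_j]$. These are the
defining relations of $\fg$.

Now $\fg_5 = 0$ implies $\gr_5 = 0$ by Nakayama's lemma, hence $H_5 = 1$.
Each $\gr_i$ is a quotient of a tensor power of the finite group $A$, so $H$
is finite.
\end{proof}

\subsection{Construction of Unramified Extensions}

For a quadratic form $Q$ on $V$, let $V_Q$ be the central extension of $V$ by
$\Z/2\Z$ with squaring map $Q$. Its commutator pairing is the polar form
$\beta_Q$ of $Q$.

\begin{lem}\label{Lemb}
If $Q(z_j) = 0$ and $\beta_Q(z_j,f_j) = 0$ for all $j$, and $Q(C_v) = 0$ for
all $v$, then $\Gamma \to V$ lifts to a homomorphism $\Gamma \to V_Q$.
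\end{lem}

\begin{proof}
The assumptions give local lifts at the real places, and local lifts at the
$\fq_j$ under which inertia has image of order $2$. At all other places there
are unramified local lifts. By the Hasse principle for the Brauer group there
is a lift to the absolute Galois group of $L$. At each finite prime it
differs from the chosen local lift by a quadratic character. By Lemma
\ref{Lodd}.i) we can twist it so that it agrees with the local lifts on all
inertia groups. It then factors through $\Gamma$.
\end{proof}

\begin{prop}\label{Plow}
Assume that the sign sets are the members of $\cC$, and that
$f_j \in \la z_j \ra$ for all $j$. Then two elements of $H$ with images
$P_0+P_1$ and $P_0+P_2$ in $V^+$ do not commute. Moreover $A$ has no direct
factor of order $2$.
\end{prop}

\begin{proof}
Choose a linear form $\lambda$ on $\fg_2$ with $\lambda(\alpha) = 1$, and put
$Q(D) = \sum_{\{i,j\} \subseteq D} \lambda([v_i,v_j])$ for
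$D \subseteq \Omega$. Lemma \ref{Lemb} applies, and
$\beta_Q(x,y) = \lambda([x,y])$ on $V^+$. Since
$[P_0+P_1,P_0+P_2] = 3\alpha = \alpha$, the first claim follows.

Next let $X_j$ be the coordinates on $V$, and take
$Q = X_i\sum_{j \ne i} X_j$. This form vanishes outside $V^+$, so Lemma
\ref{Lemb} applies again. On $V^+$ it equals $X_i$, so the preimage of $V^+$
in $V_Q$ is abelian. Thus every element of $A$ on which some $X_i$ is nonzero
has order at least $4$.
\end{proof}

\subsection{The $2$-class group of $K$}\label{SClK}

In this subsection and the next we make the assumptions of Theorem
\ref{main}.ii), with the notation chosen as in Lemma \ref{Lsign}.

Let $x \in \Gal(k^\infty/\Q)$ be an involution which generates an inertia
group at $p_3$ and restricts to $x_3$. It fixes $\sqrt{-q}$ and the
$\sqrt{\varpi_i}$. For even $j$, let $y_j \in \Gal(k^\infty/\Q)$ be a
Frobenius element over $\Q$ of the prime with inertia group $\la \tz_j \ra$.
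It commutes with $\tz_j$ and restricts to $x_3$, and we may choose it so that
it fixes $\sqrt{-q}$. Then $y_j = u_jx$ with $u_j \in H$.

The image of $u_j$ in $V/W$ is given by its action on the $\sqrt{\varpi_i}$.
For $i \not\equiv j \bmod 4$ it multiplies $\sqrt{\varpi_i}$ by the symbol
$(\varpi_i/\fq_j \cap E)$. By Lemma \ref{Lsym} this is $+1$ for odd $i$ and
$-1$ for $i = j+2$. Since $u_j \in H$, we conclude that
\begin{equation}\label{Eu}
 \text{the image of $u_j$ in $V^+$ lies in $a+W$ for all even $j$.}
\end{equation}
Now $x_3$ fixes $a+W$ pointwise, so $y_0^2 = u_0 \cdot xu_0x$ has image $0$
in $V$. This element is a Frobenius at $\fq_0$. By conjugation
$f_j \in \la z_j \ra$ for all $j$, and Proposition \ref{Plow} applies.

\begin{lem}\label{L4}
The image in $V^+$ of $A[4] = \{w \in A: 4w = 0\}$ contains $V_0$.
\end{lem}

\begin{proof}
Let $A_W \subset A_a$ be the preimages of $W$ and $W + \la a \ra$ in $A$. We
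first show that $(1-x)A_a \subseteq 2A_W$. Since
$(1+x_3)V^+ = \la P_1,P_3 \ra$, we have $(1-x)A \subseteq A_W$, and $A_a$ is
generated by $2A$, $(1-x)A$ and $g_2, g_4, g_6$. The claim is clear for $2A$,
and for $(1-x)A$ it follows from $(1-x)^2 = 2(1-x)$. For even $j$ we have
$x\tz_jx = u_j^{-1}\tz_ju_j \equiv u_j^{-2}\tz_j \bmod H_2$, because $u_jx$
commutes with $\tz_j$. Hence $(1-x)g_j = 2(u_0-u_j)$ in $A$, and this lies in
$2A_W$ by \eqref{Eu}.

In particular $(1-x)u_0 = 2w$ with $w \in A_W$. The class of $y_0^2$ in $A$
is then $(1+x)u_0 = 2(u_0-w)$. This class is both fixed and inverted by
$\tz_0$, so $4(u_0-w) = 0$. Thus the image $V_1$ of $A[4]$ contains an
element $u \in a+W$.

The subspace $V_1$ is stable under $B$, and $\tau^2 = x_2x_1 \in B$. As
$(1+\tau^2)a = P_0$, the element $(1+\tau^2)u \in V_1$ is a sum of an odd
number of the $P_j$. Such a sum generates $W$, which is the regular
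representation of the $2$-group $B/\la x_3,\zeta \ra$. Hence $V_1$ contains
$W$, $a$ and $x_2a = b$.
\end{proof}

The group $A$ has rank $7$. By Lemma \ref{L4}, at least six of its cyclic
factors have order $\le 4$, and by Proposition \ref{Plow} none has order $2$.
Therefore $\Cl_2(K) \simeq (4,4,4,4,4,4,2^n)$ with $n \ge 2$.

\subsection{Proof that $k^3 \ne k^4 = k^5$}

By Lemma \ref{LEFL} we have
$k^1 = \Q(\sqrt{p_1},\sqrt{p_2},\sqrt{p_3},\sqrt{-q}\,)$. Hence $G'$
contains $H$ with index $2$, and $G'/H$ acts on $V^+$ through $\zeta$. Thus
$G'' = [G',H]$ is a subgroup of $H$ whose image in $V^+$ is
$$ U = (1+\zeta)V^+ = \la P_0+P_1,\ P_0+P_2,\ P_0+P_3 \ra . $$
By Proposition \ref{Plow}, $G''$ is not abelian. This means that
$k^3 \ne k^4$.

From $\fg_4 = [V_0,\fg_3]$, Lemma \ref{L4} and Nakayama's lemma we get
$\gr_4 = [A[4],\gr_3]$, and so $4\gr_4 = 0$. From $[\fg_2,\fg_2] = 0$ we get
$[\gr_2,\gr_2] \subseteq 2\gr_4$. Now $G''' \subseteq H_2$. Since
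$[U,U] = \la \alpha \ra$ in $\fg$, the image of $G'''$ in $\gr_2$ lies in
$\Z\tilde\alpha + 2\gr_2$ for a single element $\tilde\alpha$. As $H_5 = 1$,
the commutator of any two elements of $G'''$ therefore lies in
$$ 2\,[\gr_2,\gr_2] \subseteq 4\gr_4 = 0 . $$
Thus $G'''$ is abelian, and $k^4 = k^5$. This proves Theorem \ref{main}.ii).

\subsection{Infinite Towers}

We use two standard facts (see \cite{Ko}). The first is Shafarevich's bound:
the relation rank of $H$ exceeds its generator rank by at most the dimension
of the unit group of $K$ modulo squares. It is therefore at most $7+16 = 23$.
The second is the refined Golod--Shafarevich inequality: if a finite
$2$-group has a minimal pro-$2$ presentation with $d$ generators and $r_i$
relations of level $i$ in the Zassenhaus filtration, then
$1 - dt + \sum r_it^i > 0$ for $0<t<1$.

Suppose that $\nu_F = 1$, so that every $C_v$ is one of the $z_j$. The
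quadratic forms vanishing at all $z_j$ form a space of dimension $28$, on
which restriction to $V^+$ is injective. Lemma \ref{Lemb} applies to a
subspace of dimension $\ge 20$. Since $H^2(V^+,\F_2)$ is the $28$-dimensional
space of quadratic forms on $V^+$, its image in $H^2(H,\F_2)$ has dimension
$\le 8$. Hence $H$ has a minimal presentation with at most $8$ relations of
level $2$. If $H$ were finite, we would have $1-7t+8t^2+15t^3 > 0$ for
$0<t<1$. But the value at $t = \frac14$ is $-\frac1{64}$. This proves Theorem
\ref{main}.iii).

\subsection{Densities}

For $i = 1,2$ let $\chi_i$ be a quartic character modulo a power of $p_i$
whose square is $(d_i/\,\cdot\,)$. For odd $n$ put
$n^* = \pm n \equiv 1 \bmod 4$. The even character $n \mapsto \chi_i(n^*)$
defines a real cyclic quartic field $R_i \supset \Q(\sqrt{p_i}\,)$. The
abelian field $R_1R_2(\sqrt{p_3}\,)$ has degree $32$ and meets $F$ in $E$.
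Hence $LR_1R_2/F$ is a totally real extension of type $(2,2,2)$.

The square roots of the eight units $\eps_v$ of $F$ generate an extension of
degree $2^8$ which contains no totally real quadratic extension of $F$. The
compositum of the two extensions thus has degree $2^{11}$ over $F$. Let
$\fq \mid q$ be a prime of degree $1$ of $F$. By Lemma \ref{Lodd}.ii), its
Frobenius in this compositum is given by the eight signs of a primary element
together with $(d_3/q)$, $(q^*/p_1)_4$ and $(q^*/p_2)_4$. By Chebotarev's
theorem these eleven signs are independent and equidistributed.

Exactly $32$ of the $2^8$ signatures have $\nu_E = 3$ and $\nu_F = 5$, and
they force $q \equiv 3 \bmod 4$ by Lemma \ref{Lodd}.iii). The primes $\fq$
belonging to case ii) therefore have density $32/2^{11}$. Each $q$ arises
from four of them, so the primes $q$ have density $1/256$. In the same way,
the primes $q$ in case iii) with $(-q/p_1)_4 = (-q/p_2)_4 = -1$ have density
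$1/1024$.

\subsection{Proof of Theorem \ref{rank2}}

Let $L$ be the Hilbert $2$-class field of $\Q(\sqrt{p_1p_2}\,)$. The strict
$2$-class group of this quadratic field is cyclic of order $8$, so $L$ is odd
and $\Gal(L/\Q)$ is dihedral of order $16$. We identify this group with the
group of maps $j \mapsto c \pm j$ of $\Omega$, and put $\sigma_c(j) = c-j$.
The two classes of reflections generate the inertia groups at $p_1$ and
$p_2$. Since there is a unit of norm $-1$, the two ramified primes of
$\Q(\sqrt{p_1p_2}\,)$ have order $2$ in the class group, and each of them
splits into four primes in $L$. Hence every $\sigma_c$ generates the inertia
group of exactly one prime $\fP_c$.

Let $F$ be the fixed field of $\sigma_0$. It is odd, because $L$ is odd and
$\fP_0$ ramifies in $L/F$. As $\sigma_0\fP_c = \fP_{-c}$, the primes
$\fp_c = \fP_c \cap F$ ($0 \le c \le 3$) are distinct, and $\fp_1$, $\fp_2$,
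$\fp_3$ split in $L$. For $c = 1,2,3$ let $\rho_c$ be a totally positive
generator of an odd power of $\fp_c$. We have $L = F(\sqrt p\,)$, where the
rational prime $p$ below $\fp_0$ has valuation $1$ at $\fp_0$. Valuations and
signs show that $p$, $\rho_1$, $\rho_2$, $\rho_3$ and the units $\eps_v$ are
independent modulo squares.

By Chebotarev's theorem and Lemma \ref{Lodd}.ii), there is a set of positive
density of primes $\fq \mid q$ of degree $1$ in $F$ such that
$(p/\fq) = (\rho_c/\fq) = -1$ for $c = 1,2,3$, and such that a primary
element $\pi_0$ for $\fq$ has any prescribed signature. Let $\fq_0$ be the
prime of $L$ above $\fq$, and label the conjugates of $\fq_0$ and $\pi_0$ by
$\Omega$ as before. We prescribe the signature so that $\{0,1,2,3,5\}$ is a
sign set. Then $q \equiv 3 \bmod 4$, and the sign sets are the members of
$\cC$. By Proposition \ref{Pfin}, $H$ is finite of derived length $\le 3$.
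Since $G/H$ is dihedral, the tower has length $\le 5$.

Let $c \in \{1,2,3\}$. The product formula gives
$(\pi_0/\fP_c) = (\pi_0/\fp_c) = (\rho_c/\fq) = -1$. The pair $\{0,c\}$ lies
in six members of $\cC$. Hence Lemma \ref{Lspin} applies to $M = L$ and
$\sigma = \sigma_c$ with $r = 3$, and it gives $(\pi_0/\fq_c) = +1$. Applying
$\sigma_0$ we get $(\pi_0/\fq_{-c}) = +1$. Moreover $(\pi_0/\fq_4) = +1$,
since $\fq_4$ has degree $2$ over $F$. By conjugation $(\pi_i/\fq_j) = +1$
for all $i \ne j$, that is, $f_j \in \la z_j \ra$. The image of $G''$ in
$V^+$ contains $(1+\tau^2)(1+\tau)V^+ = W$. So $G''$ is not abelian by
Proposition \ref{Plow}, and the tower has length $\ge 4$.

\section{The Field with Discriminant $d = -36920$}

It remains to check that Theorem \ref{main}.ii) applies to
$(d_1,d_2,d_3) = (8,5,13)$ and $q = 71$. The conditions on quadratic symbols
are immediate. We have $(40/13)_4 = (65/2)_4 = +1$ and $(104/5)_4 = -1$, so
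\eqref{E1} holds. From $-71 \equiv 9 \bmod 16$ and $-71 \equiv 4 \bmod 5$ we
get $(-71/2)_4 = (-71/5)_4 = -1$.

Put $\phi = \frac12(1+\sqrt5\,)$. By \cite[Table 2]{L2} we may take
$F = E(\sqrt\mu\,)$, where
$$ \mu = (3\sqrt2+\sqrt5\,)(1+\sqrt2\,) = 5+2\phi+2\sqrt2\,(1+\phi). $$
Let $\fq$ be the prime of degree $1$ above $71$ in $F$ defined by
$\sqrt2 \equiv 12$, $\phi \equiv 9$ and $\sqrt\mu \equiv 11$. Let $\pi$ be
primary for $\fq$, and put $\varpi = N_{F/E}\,\pi$. We denote the real places
of $E$ by the signs of $(\sqrt2,\sqrt5\,)$.

The four conjugate units
$$ -\sqrt2+1-\phi, \qquad -\sqrt2+\phi, \qquad \sqrt2+1-\phi, \qquad
   \sqrt2+\phi $$
are negative only at $(+,+)$, $(+,-)$, $(-,+)$ and $(-,-)$, respectively.
Modulo $\fq$ they are congruent to $-20$, $-3$, $4$ and $21$, and of these
only $4$ is a square modulo $71$. By Lemma \ref{Lodd}, $\varpi$ is positive
at $(-,+)$ and negative at the other three places. Thus $\nu_E = 3$.

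Table \ref{T3} lists three units $\theta = \frac12(t+\sqrt\mu\,)$ of $F$ with
$t \in E$. It gives their relative norms $\frac14(t^2-\mu)$, their residues
modulo $\fq$, and their signs. In each pair the first sign refers to
$\sqrt\mu > 0$.

\begin{table}[h]
\caption{}\label{T3}
\begin{center}
\begin{tabular}{|c|c|c||c|c|c|c|} \hline
\rsp $t$ & $N_{F/E}\,\theta$ & mod $\fq$ &
  $(+,+)$ & $(+,-)$ & $(-,+)$ & $(-,-)$ \\ \hline\hline
\rsp $1+\sqrt2\,(1+\phi)$ & $\phi$ & $66$ &
  $+\,+$ & $+\,-$ & $-\,-$ & $+\,-$ \\
\rsp $1+\sqrt2\,(1-\phi)$ & $-\phi(1+\sqrt2\,)$ & $29$ &
  $+\,-$ & $+\,+$ & $+\,+$ & $+\,-$ \\
\rsp $1-\sqrt2\,(1-\phi)$ & $-\sqrt2-\phi$ & $54$ &
  $+\,-$ & $+\,-$ & $+\,-$ & $+\,+$ \\ \hline
\end{tabular}
\end{center}
\end{table}

The product of the three units is negative at a single place of $F$, which
lies above $(-,+)$. It is not a square modulo $\fq$, since
$66 \equiv -17^2$, $29 \equiv 10^2$ and $54 \equiv 14^2 \bmod 71$. Hence
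$\pi$ is negative at this place. As $\varpi$ is positive at $(-,+)$, the
element $\pi$ is negative at both places above $(-,+)$. Above each of the
other three places of $E$ it is negative exactly once. Thus $\nu_F = 5$, and
the $2$-class field tower of $\Q(\sqrt{-9230}\,)$ has length exactly $4$.

\end{document}
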